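# The optimal iteration complexity of proximal path-following

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tran-Dinh, Kyrillidis and Cevher minimize a nonsmooth convex function over a set with a $\nu$-self-concordant barrier in $O(\sqrt\nu\log(\nu/\varepsilon))$ proximal Newton steps, starting near the analytic center. We determine the complexity of this problem up to an absolute constant. From the same starting points, $O(\sqrt\nu\log(2\Delta_0/\varepsilon))$ steps suffice, where $\Delta_0$ is the initial optimality gap. We extend the bound to arbitrary interior starting points and unbounded sets. We then prove a matching lower bound for all randomized algorithms with access to all derivatives of the barrier, even when the objective is linear.

## 1. Introduction

### 1.1 Setting

Consider the problem
$$G^\star=\min\{G(x):x\in X\}.\tag{1}$$
Here $G=\langle c,\cdot\rangle+g$ is proper, closed and convex, and $X$ is a closed convex set with nonempty interior. We assume that the minimum is attained.

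The set $X$ has a $\nu$-self-concordant barrier $f$, with $\nu\ge1$. Thus $\nabla^2f\succ0$ on $\operatorname{int}X$, $f\to\infty$ at the boundary, and
$$|D^3f(x)[h,h,h]|\le2\|h\|_x^3,\qquad \|\nabla f(x)\|_x^*\le\sqrt\nu .$$
Here $\|h\|_x^2=\langle\nabla^2f(x)h,h\rangle$, and $\|\cdot\|_x^*$ is the dual norm. An *$\varepsilon$-solution* is a point $x\in X$ with $G(x)-G^\star\le\varepsilon$.

We are given $x_0\in\operatorname{int}X\cap\operatorname{dom}G$. Put $\Delta_0=G(x_0)-G^\star$, and let $R\ge0$ satisfy
$$\langle\nabla f(x_0),x_0-x^\star\rangle\le R\quad\text{for some minimizer }x^\star.\tag{2}$$
At the analytic center one can take $R=0$.

A *proximal Newton step* at $x$ approximately minimizes a function of the form $\tau G(y)+\langle a,y\rangle+\frac12\|y-x\|_x^2$. This is the operation counted in [1]. We allow an error $\delta^2/2$ in the minimum value, where $\delta=1/100$.

### 1.2 Previous results

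**Upper bounds.** For linear $G$, the bound $O(\sqrt\nu\log(\nu/\varepsilon))$ is due to Nesterov and Nemirovskii [4, 5]. Tran-Dinh, Kyrillidis and Cevher obtained it for nonsmooth $G$, first after an initial phase [2], and then in a single phase from an approximate analytic center [1].

The method of [1] reduces a penalty parameter from $t_0$ to $O(\varepsilon/\nu)$ by a factor $1-\Theta(\nu^{-1/2})$ per step. At the analytic center, its analysis requires
$$t_0>(\nu+2\sqrt\nu)\|c+\xi_0\|^*_{x_0}\ge\Delta_0,\qquad \xi_0\in\partial g(x_0).$$
It therefore takes at least order $\sqrt\nu\log(\nu\Delta_0/\varepsilon)$ steps.

Tran-Dinh, Sun and Lu [3] extended proximal path-following to monotone inclusions, with a two-phase method of the same order. In the smooth setting, Dvurechensky and Nesterov [6] improved the constants, and Nesterov [7] studied paths from arbitrary feasible points. Smaller powers of $\nu$ are known for special structures, such as $M$-matrices [12, 13].

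**Lower bounds.** The lower bounds I know concern restricted classes of methods: short-step methods [8], particular primal–dual methods [10], or methods that stay near the central path [11]. I know of no earlier proof that $\sqrt\nu$ barrier evaluations are necessary for all algorithms.

### 1.3 New results

**Theorem 1 (upper bound).** Let $0<\varepsilon\le\Delta_0$.

**(a)** A single-phase algorithm whose only parameter is $(3\nu+R)/\varepsilon$ finds an $\varepsilon$-solution in at most
$$202\sqrt{3\nu+R}\,\bigl(1+\lceil\log_2(\Delta_0/\varepsilon)\rceil\bigr)$$
proximal Newton steps. If $\|\nabla f(x_0)\|_{x_0}^*\le1/4$, then $R=2\nu$ satisfies (2), and the bound is $O(\sqrt\nu\log(2\Delta_0/\varepsilon))$. This covers every starting point allowed in [1].

**(b)** For arbitrary $x_0$, given $R$ and a bound $\Delta\ge\Delta_0$, an $\varepsilon$-solution can be found in at most
$$348\sqrt\nu\,\bigl(1+\lceil\log_2(1+R/\nu)\rceil+\lceil\log_2(3\Delta/\varepsilon)\rceil\bigr)$$
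proximal Newton steps.

Both counts include rejected trial steps. Neither algorithm needs a subgradient of $g$, a bounded feasible set, or an analytic center.

For the lower bound we use a *barrier oracle*. At an interior point it returns $f$ and its derivatives of all orders. At any other point it returns a half-space that contains $X$ and does not contain the query in its interior. The choice of this half-space is part of the instance.

An algorithm may be randomized, knows $G$, and has unlimited computation. It works in rounds of at most $M$ queries each. A proximal Newton step costs one query.

**Theorem 2 (lower bound).** There are absolute constants $\nu_0,c_0>0$ with the following property. Let $\nu\ge\nu_0$, $R\ge0$, $0<\varepsilon\le1/2$ and $M\ge1$. There are an integer
$$N\ge c_0\sqrt\nu\,\log\frac{1+R/\nu}{\varepsilon}$$
and a distribution on instances of (1), in dimension $O(N+\nu^2\log(2NM))$, such that:

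1. All instances have the same linear objective and starting point. Each has a compact feasible set and a $C^\infty$ $\nu$-self-concordant barrier.
2. Each has $\Delta_0=1$ and satisfies (2). If $R=0$, the starting point is the analytic center.
3. Every algorithm using fewer than $N$ rounds outputs an $\varepsilon$-solution with probability at most $1/100$.

After scaling the objective, the two theorems match. For $\nu\ge\nu_0$ and $\varepsilon\le\Delta/2$, the worst-case complexity of (1), subject to (2) and $\Delta_0\le\Delta$, is
$$\boxed{\ \Theta\!\left(\sqrt\nu\,\log\frac{(1+R/\nu)\,\Delta}{\varepsilon}\right).\ }$$

The gain in iteration count over [1] is logarithmic: a factor $\log\nu$ at fixed relative accuracy. Theorem 2 shows that only constant factors remain to be gained for this problem class. It is a black-box result with large constants, and it does not exclude faster methods for explicit barriers such as that of linear programming.

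The construction also shows that the classical bound for the damped Newton method [5, §4.1] is optimal.

**Corollary 3.** For large $\Gamma$, minimizing a standard self-concordant function to additive error $1$, from a point with gap at most $\Gamma$, requires $\Omega(\Gamma)$ rounds in the worst case.

The square-root bound of [6] does not contradict this, since it also depends on the diameter of the initial level set.

**Credit for techniques.** The linear shift of the barrier comes from [1]. Bounding the length of a smooth central path by its total progress is an idea found in [6, 9], and I do not claim that removing $\log\nu$ is new for linear $G$. The dyadic counting in Lemma 5 follows Birman and Solomyak [16]. Lemmas 6 and 7 are direct versions of the conic-hull and composition rules of [4]. Hiding a chain by a random rotation is standard [14, 15]. The main new ingredient is the hard barrier of Section 3.

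### 1.4 Standard facts

We use the following facts from [5, §§4.1–4.2]. Let $x,y\in\operatorname{int}X$ and $d=\|y-x\|_x$.

* **(S1)** The open unit ball of $\|\cdot\|_x$ about $x$ lies in $\operatorname{int}X$. If $d<1$, then $(1-d)\|h\|_x\le\|h\|_y\le\|h\|_x/(1-d)$.
* **(S2)** We have $\langle\nabla f(y)-\nabla f(x),y-x\rangle\ge d^2/(1+d)$ and $f(y)\ge f(x)+\langle\nabla f(x),y-x\rangle+d-\log(1+d)$.
* **(S3)** If $d<1$, then $\|\nabla f(y)-\nabla f(x)-\nabla^2f(x)(y-x)\|_x^*\le d^2/(1-d)$. This follows by integrating (S1).
* **(S4)** The function $e^{-f/\nu}$ is concave. Consequently $\langle\nabla f(x),u-x\rangle\le\nu$ for all $u\in X$, and $f(y)\ge f(x)-\nu\log\bigl(1-\langle\nabla f(x),y-x\rangle/\nu\bigr)$.

## 2. Proof of the upper bound

### 2.1 Paths and energy

Put $\mathcal D=\operatorname{int}X\cap\operatorname{dom}G$ and
$$L(x)=\nu+\langle\nabla f(x_0),x_0-x\rangle .$$
Then $L\ge0$ on $X$, $L(x_0)=\nu$, and $L(x^\star)\le\nu+R$. For $q=(\tau,\eta)$ with $\tau>0$ and $0<\eta\le1$, define
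$$V_q=\tau(G-G^\star)+\eta L,\qquad x(q)=\arg\min(f+V_q).$$

To see that the minimizer exists, write
$$f+\eta L=\tfrac\eta2(f+L)+\bigl[(1-\tfrac\eta2)f+\tfrac\eta2L\bigr].$$
The first term is coercive by (S2). The bracket is bounded below, since (S4) gives $f\ge f(x_0)-\nu\log(L/\nu)$. Thus $f+V_q$ is closed, coercive and strictly convex.

Its unique minimizer lies in $\mathcal D$ and satisfies
$$V_q(u)-V_q(x(q))+\langle\nabla f(x(q)),u-x(q)\rangle\ge0\qquad(u\in\operatorname{dom}G).\tag{3}$$
We also allow $q=(0,1)$, with $V_q=L$ and $x(q)=x_0$. Then (3) holds with equality.

Taking $u=x_0$ and $u=x^\star$ in (3), and using (S4), gives
$$V_q(x(q))\le\nu+\min\{\tau\Delta_0+\eta\nu,\ \eta(\nu+R)\}.\tag{4}$$

For parameters $q=(\tau,\eta)$ and $q'=(\tau',\eta')$, write $x=x(q)$ and $x'=x(q')$. Define their *energy* by
$$E(q,q')=(\tau'-\tau)\bigl(G(x)-G(x')\bigr)+(\eta'-\eta)\bigl(L(x)-L(x')\bigr).$$
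Adding the two instances of (3) and using (S2) yields
$$E(q,q')\ge\langle\nabla f(x')-\nabla f(x),x'-x\rangle\ge\frac{\|x'-x\|_x^2}{1+\|x'-x\|_x}.\tag{5}$$

### 2.2 One step

A *step from $x\in\mathcal D$ at $q$* is any point $y$ with $\mathcal M(y)\le\min\mathcal M+\delta^2/2$, where
$$\mathcal M(y)=V_q(y)+\langle\nabla f(x),y-x\rangle+\tfrac12\|y-x\|_x^2 .$$
The step is *accepted* if $\|y-x\|_x\le1/10$. We call $x$ *$q$-centered* if $\|x-x(q)\|_x\le1/30$.

**Lemma 4.** Let $y$ be a step from $x\in\mathcal D$ at $q=(\tau,\eta)$, with $\tau>0$.

1. If the step is accepted, then $y\in\mathcal D$, $y$ is $q$-centered, and $V_q(y)\le V_q(x(q))+\nu$.
2. If $x$ is $q'$-centered and $E(q',q)\le1/625$, then the step is accepted.

*Proof.* Write $w=x(q)$, $H=\nabla^2f(x)$ and $S=\arg\min\mathcal M$. Strong convexity gives $\|y-S\|_x\le\delta$. Adding (3) to the optimality condition for $S$ gives
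$$\langle\nabla f(x)+H(S-x)-\nabla f(w),\,w-S\rangle\ge0.\tag{6}$$

(1) We have $\lambda:=\|S-x\|_x\le0.11$, so $y,S\in\mathcal D$. Let $e=\|w-S\|_S$. By (S2), (6), (S3) and (S1),
$$\frac{e^2}{1+e}\le\langle\nabla f(x)+H(S-x)-\nabla f(S),\,w-S\rangle\le\frac{\lambda^2}{(1-\lambda)^2}\,e .$$
Hence $e\le0.016$, and $\|w-y\|_x\le0.016/0.89+\delta\le0.03$. Therefore $\|w-y\|_y\le0.03/0.9=1/30$.

Finally, $\mathcal M(y)\le\mathcal M(w)+\delta^2/2$ implies
$$V_q(y)-V_q(w)\le0.03\sqrt\nu+\tfrac12(0.13)^2+\tfrac12\delta^2\le\nu .$$

(2) By (5), $\|w-x(q')\|_{x(q')}\le0.041$. Thus
$$d:=\|w-x\|_x\le\tfrac1{30}+\tfrac{30}{29}\cdot0.041\le0.08 .$$
Inequality (6) can be rewritten as
$$\|w-S\|_x^2\le\langle\nabla f(x)+H(w-x)-\nabla f(w),\,w-S\rangle .$$
By (S3), $\|w-S\|_x\le d^2/(1-d)$. Therefore $\|y-x\|_x\le d/(1-d)+\delta<1/10$. ∎

### 2.3 Following a segment

The basic procedure tries to cross a parameter segment in one step, and bisects the segment if that fails.

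> **Follow$(x;q,q')$.** Compute a step $y$ from $x$ at $q'$. If it is accepted, return $y$. Otherwise put $q''=(q+q')/2$ and return Follow(Follow$(x;q,q'');q'',q')$.

**Lemma 5.** If $x\in\mathcal D$ is $q$-centered, then Follow$(x;q,q')$ uses at most $1+200\sqrt{E(q,q')}$ steps. Its output is an accepted step at $q'$.

*Proof.* Let $q_\lambda=q+\lambda(q'-q)$ and
$$W(\lambda)=(\tau'-\tau)G(x(q_\lambda))+(\eta'-\eta)L(x(q_\lambda)).$$
For $0\le a<b\le1$, we have $E(q_a,q_b)=(b-a)(W(a)-W(b))$. So the energies of the $2^j$ dyadic subintervals of depth $j$ sum to $2^{-j}E(q,q')$. They are nonnegative by (5).

By Lemma 4(1) and induction in execution order, every call starts at a point centered for its left endpoint. By Lemma 4(2), a step can be rejected only on an interval of energy greater than $1/625$.

Put $z=25\sqrt{E(q,q')}$. The number of rejections is at most
$$\sum_{j\ge0}\min\{2^j,\ z^22^{-j}\}\le4z .$$
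The recursion is a full binary tree whose internal nodes are the rejections. It therefore has at most $1+8z$ nodes, and its last leaf is an accepted step at $q'$. ∎

### 2.4 Proof of Theorem 1

By Lemma 4(1) and (4), an accepted step $y$ at $(\tau,\eta)$ satisfies
$$\tau\,(G(y)-G^\star)\le2\nu+\eta(\nu+R).\tag{7}$$

**Part (a).** Put $\mu=3\nu+R$ and $T=\mu/\varepsilon$. The algorithm is the single call Follow$(x_0;(0,1),(T,1))$. Its output is an $\varepsilon$-solution by (7).

Let $J=\lceil\log_2(\Delta_0/\varepsilon)\rceil$, and consider the $J+1$ intervals of $\tau$-values
$$[0,2^{-J}T]\qquad\text{and}\qquad[2^{-j}T,2^{1-j}T]\quad(1\le j\le J).$$
The first has energy at most $2^{-J}T\Delta_0\le\mu$. An interval $[a,2a]$ has energy at most $a\,(G(x(a,1))-G^\star)\le\mu$, by (4).

Apart from at most $J$ calls on the intervals $[0,2^{-j}T]$ with $j<J$, every call belongs to the recursion subtree of one of these $J+1$ intervals. By Lemma 5, the number of steps is at most
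$$J+(J+1)(1+200\sqrt\mu)\le202(J+1)\sqrt\mu .$$

Now suppose $\|\nabla f(x_0)\|_{x_0}^*\le1/4$, and put $\ell=\|x^\star-x_0\|_{x_0}$. If $\ell>1$, let $h=(x^\star-x_0)/\ell$. The point $x_0+h$ is interior, and (S2) gives $\langle\nabla f(x_0+h),h\rangle\ge1/4$. Then (S4) gives $(\ell-1)/4\le\nu$. In every case $\ell\le4\nu+1$, so
$$\langle\nabla f(x_0),x_0-x^\star\rangle\le\ell/4\le2\nu .$$

**Part (b).** Put $\tau_1=\nu/\Delta$. Apply Follow successively along these segments.

1. Move from $(0,1)$ to $(\tau_1,1)$. The energy is at most $\tau_1\Delta_0\le\nu$.
2. Keeping $\tau=\tau_1$, halve $\eta$ a total of $\lceil\log_2(1+R/\nu)\rceil$ times. A segment ending at $q'=(\tau_1,\eta')$ has energy at most $\eta'L(x(q'))\le3\nu$, by (4). At the end, $\eta(\nu+R)\le\nu$.
3. Keeping this $\eta$, double $\tau$ a total of $\lceil\log_2(3\Delta/\varepsilon)\rceil$ times. A segment starting at $q=(\tau,\eta)$ has energy at most $\tau(G(x(q))-G^\star)\le2\nu$, by (4).

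Each segment costs at most $1+200\sqrt{3\nu}\le348\sqrt\nu$ steps. The final $\tau$ is at least $3\nu/\varepsilon$, so the output is an $\varepsilon$-solution by (7). ∎

## 3. Proof of the lower bound

In this section the optimization variable is $z=(x,s,t)\in\mathbb R^d\times\mathbb R\times\mathbb R$, and $|\cdot|$ is the Euclidean norm.

The construction hides $K$ chains, each consisting of $n\asymp\sqrt\nu$ orthonormal directions. Hard constraints force consecutive coordinates in a chain to stay close. Penalties of linear growth allow a whole chain to move by $O(n)$ at cost $O(n^2)$. Near the origin, all the penalties add up to exactly $|x|^2/2$, so derivatives reveal nothing about the undiscovered directions. Each constant-factor decrease of $s/t$ forces one more chain to move.

### 3.1 Parameters

Fix a nonincreasing $C^\infty$ function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $(-\infty,1/2]$ and $0$ on $[1,\infty)$. Define the absolute constants
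$$\Lambda=24\max\{1,\sup|\chi''|,\sup|\chi'''|\},\qquad\nu_0=(240\Lambda^3)^2 .$$
Set
$$n=\Bigl\lfloor\frac{\sqrt\nu}{240\Lambda^3}\Bigr\rfloor,\qquad\theta=(6\Lambda n)^2,\qquad b=200(\theta+3),\qquad\rho=\frac b{R+\nu-b},$$
$$K=\Bigl\lceil\frac{\log((1+R/\nu)/\varepsilon)}{4\log\Lambda}\Bigr\rceil,\qquad N=nK,\qquad d=N+\lceil32\theta^2\log(200N^2M)\rceil .$$
Then $N$ and $d$ have the sizes stated in Theorem 2.

Put $r_l=\Lambda^{-2l}$. We have $b\le400\theta\le\nu/(4\Lambda^4)$, and hence $\rho\le2b/(R+\nu)$. It follows that
$$2\rho\varepsilon\le\frac{\varepsilon}{\Lambda^4(1+R/\nu)}\le r_{2K}.\tag{8}$$

### 3.2 The chains

Define
$$\kappa(u)=\int_0^{|u|}(1-\chi(v/2))\,dv .$$
This function is smooth, even and $1$-Lipschitz. It vanishes on $[-1,1]$ and satisfies $\kappa(u)\ge|u|-2$. In particular, $\{\kappa<1\}=(-\bar u,\bar u)$ for some $\bar u\in[2,3]$.

Define even convex functions $\varphi$ and $\psi$, with value and slope zero at the origin, by
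$$\varphi''=(1+\kappa)^{-2}\ \text{ on }\mathbb R,\qquad\psi''=(1-\kappa)^{-2}\ \text{ on }(-\bar u,\bar u).$$
Set $\psi=+\infty$ elsewhere. These functions have the following properties.

* Both equal $u^2/2$ on $[-1,1]$.
* Since $|\kappa'|\le1$, we have $|\varphi'''|\le2(\varphi'')^{3/2}$ and $|\psi'''|\le2(\psi'')^{3/2}$.
* We have $|\varphi'|\le2+\int_2^\infty(v-1)^{-2}dv=3$, so $0\le\varphi(u)\le3|u|$.
* We have $\psi(u)\ge u^2/2$. Also $\psi''(u)\ge(\bar u-|u|)^{-2}$, so $\psi\to\infty$ at $\pm\bar u$.

Let $u_1,\dots,u_N$ be a uniformly random orthonormal family in $\mathbb R^d$. This is the only random part of the instance. Write
$$x_j=\langle u_j,x\rangle\quad(1\le j\le N),\qquad x_\perp=x-\sum_jx_ju_j .$$

For $1\le i\le K$, *block $i$* is the index set $I_i=\{(i-1)n+1,\dots,in\}$. Associate with it the following $2n$ linear forms and penalties.

| Type | Linear form | Penalty |
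|---|---|---|
| anchor | $x_{(i-1)n+1}/\sqrt2$ | $u^2/2$ |
| hard | $(x_j-x_{j+1})/2$, for $j,j+1\in I_i$ | $\psi$ |
| soft | $(x_j+x_{j+1})/2$, for $j,j+1\in I_i$ | $\varphi$ |
| soft | $x_{in}/\sqrt2$ | $\varphi$ |

Let $A:\mathbb R^d\to\mathbb R^{2N}\times\mathbb R^d$ list all these forms, followed by $x_\perp$. Expanding the squares gives
$$|Ax|^2=|x|^2.\tag{9}$$

Write $\Phi_a$ for the penalty of the $a$-th form. For $y=((y_a),y_\perp)\in\mathbb R^{2N}\times\mathbb R^d$, define
$$\Phi(y)=\sum_a\Phi_a(y_a)+\tfrac12|y_\perp|^2 .$$
This function is even, convex, coercive, and continuous as a map into $[0,\infty]$. Where it is finite, it is smooth and satisfies $|D^3\Phi[h,h,h]|\le2(D^2\Phi[h,h])^{3/2}$.

The set $Q=\{\Phi\le\theta\}$ is therefore the unit ball of a norm $\|\cdot\|_Q$, and its interior is $\{\Phi<\theta\}$.

### 3.3 A moving center

Let $\mathbf 1_i=\sum_{j\in I_i}u_j$. The hard coordinates of $A\mathbf 1_i$ vanish. Write $A\mathbf 1_i=v_i+v_i'$, where $v_i$ is the anchor part and $v_i'$ is the soft part. These two vectors do not depend on $u_1,\dots,u_N$.

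For $\lambda\ge0$, we have $\Phi(\lambda v_i)=\lambda^2/4$ and $\Phi(\lambda v_i')\le3n\lambda$. Hence $\|v_i\|_Q=1/(2\sqrt\theta)$ and $\|v_i'\|_Q\le3n/\theta$. With $h_i=4\sqrt{\theta r_{2i}}$, this gives
$$\|h_iv_i\|_Q=\tfrac2\Lambda\sqrt{r_{2i-1}},\qquad\|h_iv_i'\|_Q\le\tfrac2\Lambda\sqrt{r_{2i}}.$$

For $r>0$, define
$$m(r)=\sum_{i=1}^Kh_i\bigl[\chi(r/r_{2i-1})\,v_i+\chi(r/r_{2i})\,v_i'\bigr].$$
As $r$ decreases, the center of the anchor of block $i$ moves first. The centers of its soft coordinates move afterwards.

The function $m$ varies only on the disjoint intervals $[r_l/2,r_l]$. On such an interval, for $k=2,3$, we have $r^k\|m^{(k)}(r)\|_Q\le\sqrt{r_l}/12$. Consequently
$$r^k\|m^{(k)}(r)\|_Q\le\sqrt r/8\qquad(r>0,\ k=2,3).\tag{10}$$

For $z=(x,s,t)$ with $s,t>0$, put
$$r=s/t,\qquad\sigma=\sqrt{st},\qquad y(z)=\frac{Ax-t\,m(r)}{\sigma},\qquad\Psi(z)=\Phi(y(z)).$$
On the open cone $\mathcal K=\{z:s,t>0,\ \Psi(z)<\theta\}$, define
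$$f(z)=-400\,\theta\log\Bigl(1-\frac{\Psi(z)}\theta\Bigr)-(\nu-b)\log s-b\log t.\tag{11}$$

### 3.4 The function $f$ is a $\nu$-self-concordant barrier

We use one differentiation identity twice. Suppose that $w$ and $\sigma>0$ are affine functions of a real parameter, and put $y=w/\sigma$ and $e=\sigma'/\sigma$. Then $y''=-2ey'$. For any smooth, possibly vector-valued map $U$, it follows that
$$(\sigma U(y))''=\sigma D^2U[y',y'],\qquad(\sigma U(y))'''=\sigma D^3U[y',y',y']-3e\,(\sigma U(y))''.\tag{12}$$

Let $\mathcal C=\{(w,\sigma):\|w\|_Q\le\sigma\}$. On this closed convex cone, define
$$\pi(w,\sigma)=\sigma\bigl(\theta-\Phi(w/\sigma)\bigr),\qquad\pi(0,0)=0 .$$
The function $\pi$ is concave, positively homogeneous and nonnegative. Hence $\pi(v+h)\ge\pi(v)$ for all $v,h\in\mathcal C$. Therefore
$$B(w,\sigma)=-\theta\log\pi(w,\sigma)-\log\sigma$$
is convex on $\operatorname{int}\mathcal C$ and nonincreasing in every direction of $\mathcal C$.

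**Lemma 6.** At every point of $\operatorname{int}\mathcal C$:

1. $|D^3B[h,h,h]|\le8\,(D^2B[h,h])^{3/2}$ for every $h$.
2. $(D^2B[h,h])^{1/2}\le-4\,DB[h]$ for every $h\in\mathcal C$.

*Proof.* (1) Differentiate along a line with direction $h$. In the notation of (12), put
$$\omega=\theta\sigma/\pi\ge1,\qquad\alpha=(\omega D^2\Phi[y',y'])^{1/2},\qquad\beta=\pi'/\pi .$$
Then
$$B''=\alpha^2+\theta\beta^2+e^2,$$
$$B'''=\omega D^3\Phi[y',y',y']-e(3\alpha^2+2e^2)-\beta(3\alpha^2+2\theta\beta^2).$$
Since $\omega\ge1$, the first term of $B'''$ has absolute value at most $2\alpha^3$. Since $\theta\ge1$, each of the other two has absolute value at most $3(B'')^{3/2}$.

(2) For $v\in\operatorname{int}\mathcal C$, the function $\gamma(\lambda)=B(v+\lambda h)$ is defined and nonincreasing on $[0,\infty)$. Let $a=\gamma''(0)^{1/2}$. The claim is clear if $a=0$. Otherwise part (1) gives $\gamma''(\lambda)\ge(1/a+4\lambda)^{-2}$, so
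$$-\gamma'(0)\ge\int_0^\infty\gamma''(\lambda)\,d\lambda\ge a/4 .\qquad∎$$

**Lemma 7.** The cone $\mathcal K$ is convex. The function $f$ is smooth and convex on $\mathcal K$, tends to infinity at its boundary, and satisfies
$$|D^3f[h,h,h]|\le2(D^2f[h,h])^{3/2},\qquad Df[h]^2\le\nu\,D^2f[h,h].$$

*Proof.* Define
$$\xi(r)=(-m(r),\sqrt r),\qquad Z(z)=(Ax,0)+t\,\xi(s/t).$$
Then $\mathcal K=\{z:s,t>0,\ Z(z)\in\operatorname{int}\mathcal C\}$. By (10),
$$-\xi''(r)\in\mathcal C,\qquad-4\xi''(r)\pm r\xi'''(r)\in\mathcal C.\tag{13}$$
For the second inclusion, the first component has $Q$-norm at most $\frac58r^{-3/2}$, while the last component is $(1\pm\frac38)r^{-3/2}$.

Differentiate along a line in $z$, and put $e_s=s'/s$ and $e_t=t'/t$. Then $r'=r(e_s-e_t)$, and (12) gives
$$Z''=t\,\xi''(r)(r')^2,\qquad Z'''=t\,\xi'''(r)(r')^3-3e_tZ''.$$
In particular $-Z''\in\mathcal C$. Thus $Z$ is concave for the order defined by $\mathcal C$, and $\mathcal K$ is convex.

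Let $f_0=B\circ Z-\log s-\log t$. Put $a=(D^2B[Z',Z'])^{1/2}$ and $\lambda=DB[Z'']\ge0$. Then
$$f_0''=a^2+\lambda+e_s^2+e_t^2,$$
$$f_0'''=D^3B[Z',Z',Z']+3D^2B[Z',Z'']+DB[Z''']-2e_s^3-2e_t^3 .$$

By Cauchy–Schwarz and Lemma 6(2), applied to $-Z''$, we have $|D^2B[Z',Z'']|\le4a\lambda$. By (13) and the monotonicity of $B$, we have $|DB[r\xi''']|\le4DB[\xi'']$. Hence
$$|DB[Z''']|\le(4|e_s-e_t|+3|e_t|)\,\lambda .$$
Together with Lemma 6(1), these bounds give
$$|f_0'''|\le(8+12+11+4)(f_0'')^{3/2}\le40\,(f_0'')^{3/2}.$$

So $400f_0$ is convex and satisfies the third-derivative inequality with constant $2$. Up to an additive constant,
$$f=400f_0-(\nu-2b)\log s .$$
Since $\nu-2b\ge1$, the function $f$ has the same two properties.

Next, $f(\lambda z)=f(z)-\nu\log\lambda$ for all $\lambda>0$. Differentiating gives $\nabla^2f(z)z=-\nabla f(z)$ and $D^2f(z)[z,z]=\nu$. The gradient inequality follows by Cauchy–Schwarz.

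Finally, along a sequence converging to a boundary point, all three terms of (11) are bounded below. At least one tends to infinity, because $s\to0$, $t\to0$ or $\Psi\to\theta$. ∎

### 3.5 Geometry of feasible points

Define
$$\bar x(r)=\sum_{i=1}^Kh_i\,\chi(r/r_{2i-1})\,\mathbf 1_i .$$
Let $P_k$ be the orthogonal projector onto $\operatorname{span}(u_1,\dots,u_{k-1})^\perp$.

**Lemma 8.** Suppose $s,t>0$ and $\Psi(z)\le\theta$. Then, for all $1\le j,k\le N$:

1. $|x_j-t\bar x_j(r)|\le3\sqrt\theta\,\sigma$.
2. $|x-t\bar x(r)|\le\theta\sigma$.
3. $|P_kx|\le2\theta\max\{\sigma,|x_k|\}$.

*Proof.* Write $y=y(z)$. If $j_0$ is the first index of a block, its anchor coordinate is $(x_{j_0}-t\bar x_{j_0})/(\sqrt2\sigma)$. Its hard coordinates are $(x_j-x_{j+1})/(2\sigma)$. Since $\bar x_j$ is constant on the block, telescoping gives
$$|x_j-t\bar x_j|\le\sqrt2\,\sigma|y_{\rm anchor}|+2\sigma\sum_{a\text{ hard in the block}}|y_a|.\tag{14}$$
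We have $|y_{\rm anchor}|\le\sqrt{2\theta}$, and each hard coordinate has absolute value less than $3$. So the right side is at most $(2\sqrt\theta+6n)\sigma\le3\sqrt\theta\sigma$. This proves (1).

Let $Y_i$ be the sum of squares of the $n$ anchor and hard coordinates of block $i$. Since $\psi(u)\ge u^2/2$, we have $\sum_iY_i+|y_\perp|^2\le2\theta$. By (14) and Cauchy–Schwarz, $|x_j-t\bar x_j|^2\le4n\sigma^2Y_i$ for $j\in I_i$. Summing, and using $x_\perp=\sigma y_\perp$, gives
$$|x-t\bar x|^2\le8n^2\theta\sigma^2\le\theta^2\sigma^2 .$$
This proves (2).

The coefficients $h_i\chi(r/r_{2i-1})$ are nonnegative, and each is at most $\Lambda^{-2}$ times the preceding one. Hence $|P_k\bar x|\le\sqrt{2n}\,\bar x_k$. By (1) and (2),
$$|P_kx|\le\theta\sigma+\sqrt{2n}\,\bigl(|x_k|+3\sqrt\theta\sigma\bigr)\le\bigl(\theta+4\sqrt{2n\theta}\bigr)\max\{\sigma,|x_k|\}.$$
Since $32n\le\theta$, this proves (3). ∎

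### 3.6 The instance and its oracle

The ambient space is the hyperplane
$$\mathcal H=\{(x,s,t):s+\rho t=1+\rho\},$$
which has dimension $d+1$. Interiors are taken relative to $\mathcal H$. The instance is
$$X=\operatorname{cl}(\mathcal K\cap\mathcal H),\qquad G(z)=s,\qquad z_0=(0,1,1).$$

The set $X$ is compact by Lemma 8(2). A self-concordant function whose domain contains no line has a positive definite Hessian [5, Theorem 4.1.3]. So, by Lemma 7, the restriction of $f$ to $\mathcal H$ is a $\nu$-self-concordant barrier for $X$.

Since $m(1)=0$, we have $\Psi(z_0)=0$. This is the minimum of $\Psi$, so $z_0\in\operatorname{int}X$ and
$$\nabla f(z_0)=(0,-(\nu-b),-b).$$

Let $\hat x=\sum_ih_i\mathbf 1_i$. For $r\le r_{2K}/2$ we have $m(r)=A\hat x$, and hence $\Psi(t\hat x,s,t)=0$. Letting $s\to0$ in $\mathcal H$ shows that
$$z^\star=(t^\star\hat x,\,0,\,t^\star)\in X,\qquad t^\star=1+1/\rho .$$
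Thus $G^\star=0$, $\Delta_0=1$, and
$$\langle\nabla f(z_0),z_0-z^\star\rangle=b/\rho-(\nu-b)=R .$$
If $R=0$, then $\nabla f(z_0)$ is normal to $\mathcal H$, so $z_0$ is the analytic center. This proves assertions 1 and 2 of Theorem 2.

The oracle $\mathcal O$ answers a query $z\in\mathcal H$ by the first applicable rule.

1. If $s\le0$ or $t\le0$, return the corresponding half-space $\{s\ge0\}$ or $\{t\ge0\}$.
2. If $\Psi<\theta$ on the whole segment $[z_0,z]$, return the value and all derivatives of (11) at $z$.
3. Otherwise, let $\tilde z$ be the first point of the segment with $\Psi(\tilde z)=\theta$. Return the half-space $\{z'\in\mathcal H:\langle\nabla\Psi(\tilde z),z'-\tilde z\rangle\le0\}$.

By convexity, rule 2 applies exactly when $z\in\operatorname{int}X$.

The half-space in rule 3 contains $X$, because $X$ is convex and $\Psi\le\theta$ on $X$ near $\tilde z$. Moreover, $\sigma(\theta-\Psi)=\pi\circ Z$ is concave on $[z_0,\tilde z]$, since $Z$ is $\mathcal C$-concave and $\pi$ is concave and monotone. It equals $\theta$ at $z_0$ and $0$ at $\tilde z$. Hence $\langle\nabla\Psi(\tilde z),\tilde z-z_0\rangle>0$. The half-space is therefore proper, and $z$ is not in its interior. So $\mathcal O$ is a valid barrier oracle.

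### 3.7 Each round reveals at most one direction

For $1\le k\le N$, call $z=(x,s,t)$ *$k$-blind* if
$$|x_j|\le\frac{|P_kx|}{4\theta}\qquad\text{for all }k\le j\le N.$$
Let $i$ be the block containing $k$, and define the open set
$$\Omega_k=\{z:\ s,t>0,\ \ r>r_{2i},\ \ |x_j|<\sigma\text{ for all }k\le j\le N\}.$$

**Lemma 9.** If $z$ is $k$-blind, $s,t>0$ and $\Psi(z)\le\theta$, then $z\in\Omega_k$.

*Proof.* By Lemma 8(3), $|x_j|\le\frac12\max\{\sigma,|x_k|\}$ for all $j\ge k$. Taking $j=k$ gives $|x_k|\le\sigma/2$. Hence $|x_j|\le\sigma/2$ for all $j\ge k$.

Suppose $r\le r_{2i}$. Then
$$t\bar x_k(r)=th_i\ge4t\sqrt{\theta r}=4\sqrt\theta\,\sigma .$$
Lemma 8(1) now gives $x_k\ge\sqrt\theta\,\sigma>\sigma/2$, a contradiction. ∎

**Lemma 10.** For each $1\le k\le N$, there is an answering rule $\mathcal O_k$ that depends only on $u_1,\dots,u_k$ and agrees with $\mathcal O$ on every $k$-blind query.

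*Proof.* Call one of the $2N$ forms *old* if it involves only $x_1,\dots,x_k$, and *new* otherwise. For $s,t>0$, define
$$\Psi_k(z)=\sum_{a\text{ old}}\Phi_a\!\left(\frac{(Ax)_a-t\,m_a(r)}\sigma\right)+\frac{|x|^2-\sum_{a\text{ old}}(Ax)_a^2}{2\sigma^2}.$$
Since $m$ is deterministic, $\Psi_k$ depends only on $u_1,\dots,u_k$.

We claim that $\Psi=\Psi_k$ on $\Omega_k$. When $r>r_{2i}$, the vector $m(r)$ is supported on the blocks before $i$ and on the anchor of block $i$. All these forms are old. Each new form involves only coordinates $x_j$ with $j\ge k$. Thus, on $\Omega_k$, each new coordinate satisfies
$$y_a=(Ax)_a/\sigma,\qquad|y_a|<1,\qquad\Phi_a(y_a)=y_a^2/2 .$$
The claim follows from (9).

Define $\mathcal O_k$ by the same three rules as $\mathcal O$, with $\Psi_k$ in place of $\Psi$ throughout, including in (11).

Let $z$ be a $k$-blind query. If $s\le0$ or $t\le0$, the answers agree. Otherwise every point of $[z_0,z]$ has $s,t>0$. Every such point is also $k$-blind, because its $x$-component is a multiple of that of $z$.

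The answer of $\mathcal O$ is determined by $\Psi$ near $[z_0,z]$ under rule 2, and near $[z_0,\tilde z]$ under rule 3. On the relevant segment $\Psi\le\theta$, so that segment lies in $\Omega_k$ by Lemma 9. Since $\Omega_k$ is open and $\Psi=\Psi_k$ there, the answers agree. ∎

### 3.8 Proof of Theorem 2

It remains to prove assertion 3. Pad the algorithm to exactly $N-1$ rounds, and regard its output as a query in round $N$. Consider the simulated run in which round $k$ is answered by $\mathcal O_k$.

In this run, the queries of round $k$ depend only on $u_1,\dots,u_{k-1}$ and the algorithm's randomness. Conditionally on these, each $u_j$ with $j\ge k$ is uniform on the unit sphere of the range of $P_k$. That range has dimension greater than $d-N$.

For a uniform unit vector $u\in\mathbb R^D$ and a fixed vector $v$, the spherical cap bound [17, Lemma 2.2] gives
$$\Pr\bigl(|\langle u,v\rangle|>\gamma|v|\bigr)\le2e^{-D\gamma^2/2}.$$
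Apply it with $\gamma=1/(4\theta)$, and take a union bound over at most $NM$ queries and $N$ directions. Except with probability
$$2N^2M\exp\Bigl(-\frac{d-N}{32\theta^2}\Bigr)\le\frac1{100},$$
every query of round $k$ is $k$-blind, for every $k$.

On this event, Lemma 10 and induction on $k$ show that the real and simulated runs coincide. In particular, the real output $z=(x,s,t)$ is $N$-blind.

Suppose that this output is an $\varepsilon$-solution, so that $z\in X$ and $s\le\varepsilon\le1/2$. Every point of $[z_0,z)$ is interior and $N$-blind. By Lemma 9, each has $r>r_{2K}$. Passing to the limit and using (8), we obtain
$$s\ge r_{2K}\,t\ge2\rho\varepsilon t=2\varepsilon(1+\rho-s)>\varepsilon .$$
This is a contradiction, so the algorithm succeeds with probability at most $1/100$. ∎

### 3.9 Proof of Corollary 3

Take the instance above with $\nu=\nu_0$ and $\varepsilon=1/2$, and put $F=f+8\nu s$. This function is standard self-concordant, and its oracle is equivalent to that of $f$.

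For $z\in\operatorname{int}X$, concavity of $e^{-f/\nu}$ gives $f((z+z^\star)/2)\le f(z)+\nu\log2$. Hence
$$\min F\le F(z)+\nu\log2-4\nu s .$$
If $F(z)\le\min F+1$, it follows that $s\le1/2$. By Theorem 2, finding such a point requires $\Omega(\log(1+R/\nu))$ rounds.

On $X$ we have $\langle\nabla f(z_0),z_0-z\rangle=R(1-s)\le R$. By (S4),
$$F(z_0)-\min F\le\nu\bigl(8+\log(1+R/\nu)\bigr).$$
For $\Gamma\ge16\nu_0$, choose $R$ so that the right side equals $\Gamma$. Then $\log(1+R/\nu)\ge\Gamma/(2\nu_0)$, which proves the corollary. ∎
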